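# Cusp forms and the top-degree cohomology of Out(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For odd $n$, we show that the rational cohomology of $\mathrm{Out}(F_n)$ in its virtual cohomological dimension $2n-3$ is at least as large as the space of cusp forms of weight $n-1$ for $\mathrm{SL}_2(\mathbb Z)$. For even $n$ we prove a similar bound in degree $2n-4$. This disproves the Church–Farb–Putman stability conjecture for $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$. It also shows that Kontsevich's Lie algebra of symplectic derivations has infinite-dimensional abelianization. The proof adapts van Zelm's argument for bielliptic cycles from curves to graphs.

## 1. Introduction

Cohomology has rational coefficients unless others are shown. The group $\mathrm{Out}(F_n)$ has virtual cohomological dimension $2n-3$ [CV]. Morita [Mo] conjectured that $H^{2n-3}(\mathrm{Out}(F_n))$ always vanishes. Church, Farb and Putman [CFP] conjectured that, for fixed $i$, the groups
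$$H^{2n-2-i}(\mathrm{Aut}(F_n))\quad\text{and}\quad H^{2n-3-i}(\mathrm{Out}(F_n))$$
stabilize as $n\to\infty$. See [Br] for a survey of both conjectures.

### Previous results

* Bartholdi [Ba] found by computer that $H^{11}(\mathrm{Out}(F_7))=\mathbb Q$, which disproves Morita's conjecture; see also [MSS]. Complete computations now reach $n=8$ [O8]. To my knowledge, no nonzero top-degree class was known for any $n>8$.
* The Euler characteristic forces many odd-degree classes to exist for large $n$ (Borinsky–Vogtmann [BV]), but it does not determine their degrees.
* For even $n$, Morita [Mo] defined one class in $H_{2n-4}(\mathrm{Out}(F_n))$. Its nonvanishing was checked for $n\le 8$ (see [CHKV]). I understand that Kupers, Miller and Patzt [KMP] have recently proved it for all even $n$, using $\mathrm{GL}_n(\mathbb Z)$. I have not been able to consult their text. I do not use it, and I claim no novelty for the mere nonvanishing of this group.
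* Conant [Co] found cusp forms in the cohomology of $\mathrm{Out}(F_3)$ with *twisted* coefficients. Conant, Hatcher, Kassabov and Vogtmann [CHKV] glue classes of small rank to produce candidate classes with trivial coefficients.

### New results

Let $\rho_n\colon \mathrm{Out}(F_n)\to \mathrm{GL}_n(\mathbb Z)$ be the natural map. Let $s_k$ be the dimension of the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$. For even $k$ we have $s_k=k/12+O(1)$.

**Theorem.**

**(a)** For odd $n\ge7$, the image of $\rho_n^*$ in $H^{2n-3}(\mathrm{Out}(F_n))$ has dimension at least $s_{n-1}$. In particular, $H^{2n-3}(\mathrm{Out}(F_n))\neq0$ for $n=13$ and for every odd $n\geq17$.

**(b)** For even $n\ge 6$, the image of $\rho_n^*$ in $H^{2n-4}(\mathrm{Out}(F_n))$ has dimension at least $s_n+1$. In particular, the Morita class does not span $H_{2n-4}(\mathrm{Out}(F_n))$ for $n=12$ or for any even $n\ge16$.

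The map $H^*(\mathrm{Out}(F_n))\to H^*(\mathrm{Aut}(F_n))$ is injective (Kawazumi; see [CHKV, §1.3]). This gives the following.

**Corollary 1.** The dimensions of $H^{2n-3-i}(\mathrm{Out}(F_n))$ for $i=0,1$, and of $H^{2n-2-i}(\mathrm{Aut}(F_n))$ for $i=1,2$, are unbounded in $n$. The Church–Farb–Putman conjecture is therefore false for both families, even if the stable value is allowed to depend on the parity of $n$.

Let $\mathfrak h$ be the direct limit over $g$ of the Lie algebras of symplectic derivations of the free Lie algebra on $\mathbb Q^{2g}$, including the degree-zero part $\mathfrak{sp}_{2g}$. Kontsevich's theorem identifies the weight $2n-2$ part of $H_1(\mathfrak h)$ with $H^{2n-3}(\mathrm{Out}(F_n))$; see [Ko, MSS].

**Corollary 2.** The abelianization of $\mathfrak h$ is infinite-dimensional.

The theorem gives only lower bounds, and it leaves the top degree open for even $n$.

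### Method

Van Zelm [vZ], following Graber and Pandharipande [GP], studies the locus of bielliptic curves by pulling it back along a gluing map. There it becomes a diagonal, whose Künneth components are detected by a cusp form.

We follow the same plan. Curves whose Jacobian has an elliptic factor are replaced by graphs whose Jacobian torus splits off a small orthogonal factor up to isogeny (§3). We pull these loci back along the map that glues $n-3$ edges to a graph of rank three (§4). They become diagonal conditions: the two ends of each new edge must have the same image in a 2-torus. Cusp forms then detect the top Künneth component (§§5–7).

The cycles used are generalized modular symbols in the sense of Ash and Borel [AB]. Their restriction to parabolic subgroups is a geometric form of the product–coproduct compatibility in [AMP, BCGP]. Related families of classes of $\mathrm{GL}_n(\mathbb Z)$ attached to modular forms appear in [BCG]. No results from these four papers are needed below.

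## 2. Cycles and their classes

Let a virtually torsion-free discrete group $G$ act smoothly and properly on a contractible manifold $X$. Let $V$ be a finite-dimensional $\mathbb QG$-module. A *cycle* of codimension $p$ is a formal sum $\sum_{i\in I}X_i\otimes v_i$, where:

* $I$ is a $G$-set;
* $(X_i)$ is a locally finite family of closed, co-oriented submanifolds of codimension $p$;
* $gX_i=X_{gi}$ as co-oriented submanifolds, and $gv_i=v_{gi}$ in $V$.

A cycle has a class in $H^p(G;V)$. To define it, take a torsion-free normal subgroup $G'$ of finite index. Push the section $(v_i)$ forward along the proper co-oriented immersion $(\bigsqcup X_i)/G'\to X/G'$. The result is $G$-invariant.

This construction commutes with maps of coefficients, with restriction to subgroups, and with pullback along equivariant smooth maps transverse to all the $X_i$.

**Lemma 3.** Let $H$ act on $Y$ as above, and linearly on a lattice $N$, so that $G=N\rtimes H$ acts on $Y\times N_{\mathbb R}$. Let $V$ be an $H$-module. Consider a cycle
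$$\sum_i (Y_i\times S_i)\otimes v_i$$
indexed by an $H$-set. Assume that $Y_i$ has codimension $p$, and that $S_i$ is the preimage of a closed co-oriented submanifold of $N_{\mathbb R}/N$ of codimension $k$, with class $[S_i]\in H^k(N)$.

Then the class of the cycle lies in the $p$-th step of the Hochschild–Serre filtration of $H^{p+k}(G;V)$. Its image in $E_\infty^{p,k}$ is represented by
$$\Big[\sum_i Y_i\otimes[S_i]\otimes v_i\Big]\in E_2^{p,k}=H^p(H;H^k(N)\otimes V).$$

*Proof.* The family $(Y_i)$ is locally finite because the torus is compact. By passing to a normal subgroup of finite index and taking invariants, we may assume that $H$ is torsion-free.

We then have a torus bundle $\pi\colon T\to Y/H$ and a proper co-oriented immersion $\iota\colon(\bigsqcup Y_i)/H\to Y/H$. The $S_i\otimes v_i$ define a class $\sigma\in H^k(\iota^*T;V)$, and the class of the cycle is its Gysin image.

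The Gysin map comes from a morphism $\iota_*\iota^*\mathcal K\to\mathcal K[p]$ that is natural in the complex of sheaves $\mathcal K$. Apply it to
$$R\pi_*V\longleftarrow\tau_{\le k}R\pi_*V\longrightarrow R^k\pi_*V[-k].$$
Since $\sigma$ has degree $k$, it lifts to the middle term, which gives the filtration statement. Its image in the right-hand term is its fibrewise class, which gives the formula. ∎

## 3. The splitting cycles

Let $L$ be a lattice of rank $n\ge3$, and let $X(L)$ be the cone of positive definite symmetric bilinear forms on $L_{\mathbb R}$. We write $Q(v)=Q(v,v)$.

A *frame of determinant* $m\geq 1$ is a tuple $\tau=(a,b;x,y)$, with $a,b\in L$ and $x,y\in L^*$, such that
$$T_\tau=\begin{pmatrix}x(a)&x(b)\\ y(a)&y(b)\end{pmatrix}$$
has determinant $m$. Put $U_\tau=\ker x\cap\ker y\subset L_{\mathbb R}$. Let $\Pi_\tau$ be the projector onto the plane $\langle a,b\rangle$ along $U_\tau$. By Cramer's rule, $m\Pi_\tau$ preserves $L$.

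Choose a basis $v_1,\dots,v_{n-2}$ of $U_\tau$, and define
$$D_\tau=\{Q: Q(a,v_i)=Q(b,v_i)=0\text{ for all }i\},\qquad D'_\tau=D_\tau\cap\{Q(a,b)=0\}.$$
These submanifolds have codimensions $2n-4$ and $2n-3$. Co-orient them by
$$\Omega_\tau=\bigwedge_{i=1}^{n-2}\big(dQ(a,v_i)\wedge dQ(b,v_i)\big)\qquad\text{and}\qquad \Omega_\tau\wedge dQ(a,b).$$
Changing the basis of $U_\tau$ multiplies $\Omega_\tau$ by the square of a determinant, so the co-orientations depend only on $\tau$.

The group $\mathrm{SL}_2(\mathbb Z)^2$ acts freely on frames by changing the pairs $(a,b)$ and $(x,y)$. This does not change the co-oriented submanifold $D_\tau$. Set
$$\mathcal A_m=\sum_{T_\tau=\mathrm{diag}(m,1)}D'_\tau,\qquad\qquad \mathcal B_m=\sum_{\{\det T_\tau=m\}/\mathrm{SL}_2(\mathbb Z)^2}D_\tau .$$
Both sums are $\mathrm{GL}(L)$-invariant.

They are also locally finite. If $Q\in D_\tau$, then $\Pi_\tau$ is $Q$-orthogonal, so $m\Pi_\tau$ is an integral endomorphism of $Q$-operator norm $m$. For $Q$ in a compact set there are finitely many such endomorphisms. Each comes from finitely many classes of frames, because $\mathbb Za+\mathbb Zb$ and $\mathbb Zx+\mathbb Zy$ have index at most $m$ in their saturations. For $\mathcal A_m$, use instead the integral endomorphisms $x(\cdot)a$ and $y(\cdot)b$. For $Q\in D'_\tau$ these have norms $m$ and $1$, and they determine $\tau$ up to finitely many choices.

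We obtain classes
$$A_m\in H^{2n-3}(\mathrm{GL}(L)),\qquad B_m\in H^{2n-4}(\mathrm{GL}(L)).$$

We also need versions in rank three with coefficients. Let $W=\mathbb Z^3$ and $V_r=\mathrm{Sym}^r(\Lambda^2W^*_{\mathbb Q})$. Using the same index sets for the lattice $W$, define
$$\bar A_m=\Big[\sum D'_\tau\otimes(x\wedge y)^r\Big]\in H^3(\mathrm{GL}(W);V_r),$$
$$\bar B_m=\Big[\sum D_\tau\otimes(x\wedge y)^r\Big]\in H^2(\mathrm{GL}(W);V_r).$$

## 4. Pulling back along the gluing map

**Proposition 4.** Let $n=r+3$ with $r\ge3$. For $p=2,3$ there is a linear map
$$R\colon H^{p+2r}(\mathrm{Out}(F_n))\to H^p(\mathrm{Out}(F_3);V_r)$$
such that, for all $m$,
$$R(\rho_n^*A_m)=\rho_3^*\bar A_m,\qquad R(\rho_n^*B_m)=\rho_3^*\bar B_m.$$

*Proof.* Write $F_n=F_3*\langle z_1,\dots,z_r\rangle$. Correspondingly, $L=H_1(F_n;\mathbb Z)=W\oplus M$, where $M$ has basis $z_1,\dots,z_r$. Let $P=W^r\rtimes \mathrm{GL}(W)$ be the group of automorphisms of $L$ that preserve $W$ and act trivially on $L/W$.

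**Step 1: a model for restriction to $P$.** Choose $q_0\in X(M)$ for which $M_{\mathbb Q}$ has no nontrivial orthogonal decomposition. This excludes only countably many proper linear subspaces of forms. Scale $q_0$ so that $q_0\ge1$ on $M\setminus 0$.

For $q\in X(W)$, let $\mu(q)$ be the minimum, over all bases of $W$, of the largest value of $q$ on the basis. This function is invariant and locally bounded. Fix $m$, and choose a smooth $\mathrm{GL}(W)$-invariant function $t>m^2\mu$ on $X(W)$. Define a $P$-equivariant map
$$j\colon X(W)\times W_{\mathbb R}^r\to X(L)$$
by
$$j(q,u)\Big(w+\sum n_iz_i\Big)=q\Big(w-\sum n_iu_i\Big)+t(q)\,q_0\Big(\sum n_iz_i\Big).$$

We claim that if $Q=j(q,u)$ lies in $D_\tau$ for a frame of determinant $m$, then $a,b\in W$.

Every vector of $L\setminus W$ has $Q$-value at least $t(q)$. For $w$ in a basis realizing $\mu(q)$, we have
$$Q(m\Pi_\tau w)\le m^2\mu(q)<t(q).$$
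Hence $\Pi_\tau$ preserves $W_{\mathbb R}$. Being self-adjoint, it also preserves the orthogonal complement of $W_{\mathbb R}$, which projects isometrically onto $(M_{\mathbb R},t(q)q_0)$. So it induces a rational $q_0$-orthogonal projector on $L_{\mathbb Q}/W_{\mathbb Q}=M_{\mathbb Q}$, of rank at most $2<r$. By the choice of $q_0$, this projector is zero. This proves the claim.

**Step 2: the intersection.** Let $\tau$ be a frame with $a,b\in W$. Then $\tau'=(a,b;x|_W,y|_W)$ is a frame of $W$ with the same matrix. The space $U_\tau$ has a basis
$$c,\ z_1-w_1,\ \dots,\ z_r-w_r,$$
where $c$ spans $U_{\tau'}$, and $w_i\in\langle a,b\rangle$ satisfies $x(w_i)=x(z_i)$ and $y(w_i)=y(z_i)$. The defining functions of $D_\tau$ pull back under $j$ to
$$q(a,c),\quad q(b,c),\qquad -q(a,u_i+w_i),\quad -q(b,u_i+w_i)\qquad(1\le i\le r).$$

The first two define $D_{\tau'}$. For $q\in D_{\tau'}$, the functionals $q(a,\cdot)$ and $q(b,\cdot)$ vanish on $c$, so they are obtained from $x|_W$ and $y|_W$ by a $2\times2$ matrix $C$. Evaluating on $a$ and $b$ shows that $CT_\tau$ is the Gram matrix of $a,b$. Thus $\det C>0$.

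It follows that $j$ is transverse to $D_\tau$, with preimage
$$D_{\tau'}\times\{u: x(u_i)=-x(z_i),\ y(u_i)=-y(z_i)\text{ for all }i\}.$$
The second factor is co-oriented by $\bigwedge_i dx(u_i)\wedge dy(u_i)$. The same holds with $D'$ in place of $D$, since $Q(a,b)$ pulls back to $q(a,b)$.

The extensions of a given $\tau'$ to $L$ correspond to arbitrary choices of the integers $x(z_i)$ and $y(z_i)$. Summing over them gives
$$j^*\mathcal A_m=\sum_{\tau'}D'_{\tau'}\times S_{\tau'},\qquad j^*\mathcal B_m=\sum_{\tau'}D_{\tau'}\times S_{\tau'},$$
where
$$S_{\tau'}=\{u: x(u_i),y(u_i)\in\mathbb Z\text{ for all }i\}.$$
Modulo $W^r$, this is the fibre over $0$ of the submersion $(x,y)^r\colon (W_{\mathbb R}/W)^r\to(\mathbb R^2/\mathbb Z^2)^r$. Therefore
$$[S_{\tau'}]=(x\wedge y)\times\dots\times(x\wedge y)\in H^{2r}(W^r).\tag{1}$$

**Step 3: gluing.** Consider the automorphisms of $F_n$ that restrict to an automorphism of $F_3$ and send each $z_i$ to $g_i^{-1}z_ih_i$, with $g_i,h_i\in F_3$. They form a group $F_3^{2r}\rtimes\mathrm{Aut}(F_3)$. Let $\Gamma$ be its quotient by the normal subgroup of conjugations of $F_n$ by elements of $F_3$. We get a homomorphism $\Gamma\to\mathrm{Out}(F_n)$ and an extension
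$$1\to F_3^{2r}\to\Gamma\to\mathrm{Out}(F_3)\to1.\tag{2}$$
In the language of [CHKV], $\Gamma=\Gamma_{3,2r}$, and the homomorphism glues $2r$ leaves in pairs.

The action on $L$ maps (2) to the extension $1\to W^r\to P\to \mathrm{GL}(W)\to1$. On quotients this map is $\rho_3$. On kernels it is $(g_i,h_i)_i\mapsto([h_i]-[g_i])_i$.

The top row of the spectral sequence of (2) is row $2r$, with coefficients $H^{2r}(F_3^{2r})=(W_{\mathbb Q}^*)^{\otimes2r}$. No differential enters this row. Hence there is an edge map
$$H^{p+2r}(\Gamma)\to E_\infty^{p,2r}\subset H^p\big(\mathrm{Out}(F_3);(W_{\mathbb Q}^*)^{\otimes 2r}\big).$$
Let $R_0$ be pullback to $\Gamma$, followed by this edge map and the natural projection $(W_{\mathbb Q}^*)^{\otimes2r}\to V_r$.

Since $H^2(F_3)=0$, the difference map $F_3\times F_3\to W$ pulls $x\wedge y$ back to $-(x\otimes y-y\otimes x)$. So the class (1) maps to $(-2)^r(x\wedge y)^r\in V_r$. By Step 2, Lemma 3 and naturality of the spectral sequence, $R=(-2)^{-r}R_0$ has the required properties. It does not depend on $m$. ∎

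## 5. Injectivity in rank three

Conant [Co] compared $H^3(\mathrm{Out}(F_3);V)$ and $H^3(\mathrm{GL}_3(\mathbb Z);V)$ for even polynomial representations by matching presentations. We need the following statement about the natural map.

**Proposition 5.** For every finite-dimensional $\mathbb Q\mathrm{GL}(W)$-module $V$, the map
$$\rho_3^*\colon H^*(\mathrm{GL}(W);V)\to H^*(\mathrm{Out}(F_3);V)$$
is injective.

*Proof.* Let $\mathcal O$ be reduced Outer space in rank three, with no normalization of total length. Its points are marked metric graphs with no separating edges and with all valences at least three. By [CV], it is contractible and $\mathrm{Out}(F_3)$ acts on it properly. It is a union of finitely many orbits of open cones, whose coordinates are the edge lengths $\ell_e$. Faces arise by collapsing forests.

Define the Jacobian map $J\colon\mathcal O\to X(W)$ by giving a 1-cycle $\sum n_ee$ the value $\sum \ell_en_e^2$. This map is continuous, equivariant, and linear on each cone.

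Let $G'\subset\mathrm{GL}(W)$ be the principal congruence subgroup of level 3, and put $\Gamma'=\rho_3^{-1}(G')$. Both groups are torsion-free, the second because $\ker\rho_3$ is torsion-free [BT]. We obtain a map of classifying spaces
$$J\colon\mathcal O/\Gamma'\to \mathcal M=X(W)/G'.$$
The target is a connected oriented 6-manifold. Restriction to $G'$ is injective on cohomology, so it suffices to show that $J^*$ is injective.

*The map $J$ is proper.* Over a compact subset of $\mathcal M$, the lengths of embedded circles are bounded below by a positive constant, and $W$ has a basis of bounded norm. Every edge is nonseparating, so it occurs in some member of that basis. Hence the edge lengths are bounded above. These bounds define a compact subset of each of the finitely many cones, taken together with its faces.

*A six-dimensional cycle.* Consider the cones whose underlying graph is the complete graph $K_4$. Each edge of $K_4$ is the intersection of two triangles, so its length is, up to sign, their inner product. Thus $J$ maps each such cone diffeomorphically onto an open subset of $X(W)$. Orient the cone by this map, and let $Z$ be the sum of all these oriented cones.

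A codimension-one face of such a cone is a graph with a four-valent vertex $v$. Two edges $f_1,f_2$ run from $v$ to a second vertex, two edges $g_1,g_2$ run from $v$ to a third, and one edge joins those two vertices. Of the three ways to split $v$ by inserting an edge $e$, exactly two give $K_4$:
$$\{f_1,g_1\mid f_2,g_2\}\qquad\text{and}\qquad\{f_1,g_2\mid f_2,g_1\}.$$
The inner product of the homology classes $f_1-f_2$ and $g_1-g_2$ vanishes on the face. It equals $\ell_e$ on the first cone and $-\ell_e$ on the second. So the two cones map to opposite sides of their common face, and their boundary contributions cancel.

Hence $Z$ defines a Borel–Moore 6-cycle on $\mathcal O/\Gamma'$. We have $J_*Z=\delta[\mathcal M]$ with $\delta>0$, because every cone of $Z$ is mapped preserving orientation. For $\xi\in H^*(\mathcal M;V)$, the projection formula gives
$$J_*(J^*\xi\cap Z)=\delta\,\xi\cap[\mathcal M].$$
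By Poincaré duality, $J^*\xi=0$ implies $\xi=0$. ∎

## 6. Rank two and modular forms

Let $\overline W=\mathbb Z^2$. For $a,c\in\overline W$ with $\det(a,c)>0$, put
$$\gamma_{a,c}=\{q\in X(\overline W):q(a,c)=0\},$$
co-oriented by $dq(a,c)$.

Identify $X(\overline W)/\mathbb R_{>0}$ with the upper half-plane by sending $z$ to the form $|v_1-zv_2|^2$. Then $\gamma_{a,c}$ becomes the geodesic joining the cusps $a_1/a_2$ and $c_1/c_2$. Since $\mathrm{GL}_2^+(\mathbb R)$ acts transitively on positive bases, the co-orientations direct all these geodesics from the first cusp to the second, up to one global sign.

For even $k\ge2$, define
$$\omega_m^{k}=\Big[\sum_{\det(a,c)=m}\gamma_{a,c}\otimes c^k\Big]\in H^1(\mathrm{SL}_2(\mathbb Z);\mathrm{Sym}^k\overline W_{\mathbb Q}).$$
The sum is locally finite by the argument of §3.

There are $s_{k+2}+1$ Hecke eigenforms $f$ of weight $k+2$ whose Fourier coefficients $a_m(f)$ satisfy $a_1(f)=1$. One of them is the Eisenstein series, with $a_m=\sigma_{k+1}(m)$. The sequences $(a_m(f))_{m\ge1}$ are linearly independent, since no nonzero constant is a modular form of positive weight.

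**Lemma 6.** For each such $f$ there is a linear functional $\phi_f$, with values in $\mathbb C$, such that $\phi_f(\omega_m^k)=a_m(f)$ for all $m\geq1$.

*Proof.* Suppose first that $f$ is cuspidal. The rule $v^k\mapsto f(z)(v_1-zv_2)^k\,dz$ is an invariant closed 1-form with values in the dual of $\mathrm{Sym}^k\overline W_{\mathbb C}$. It decays exponentially at the cusp. It therefore defines a compactly supported class, which pairs with our cycles by integration.

The $\mathrm{SL}_2(\mathbb Z)$-orbits of pairs of determinant $m$ have representatives
$$c=(\alpha,0),\qquad a=-(\beta,\delta),\qquad \alpha\delta=m,\quad \alpha>0,\quad 0\le\beta<\delta.$$
Up to a nonzero constant independent of $m$, the pairing with $\omega_m^k$ is
$$\sum_{\alpha,\beta,\delta}\alpha^k\int_{\beta/\delta}^{i\infty}f(z)\,dz
=\int_0^{i\infty}\sum_{\alpha,\beta,\delta}\frac{\alpha^{k+1}}{\delta}f\Big(\frac{\alpha z+\beta}{\delta}\Big)dz .$$
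The integrand on the right is the Hecke transform $T_mf=a_m(f)f$. So the pairing equals
$$a_m(f)\,\frac{i}{2\pi}L(f,1).$$
By the functional equation, $L(f,1)$ is a nonzero multiple of $L(f,k+1)$. The latter is nonzero because the Euler product converges absolutely there; note that $k\ge10$ when a cusp form exists. Rescaling gives $\phi_f$.

For the Eisenstein series, restrict to the group generated by $z\mapsto z+1$ and apply the invariant functional $c^k\mapsto c_2^k$. Then evaluate on a closed horocycle of height greater than $m$. This horocycle meets only vertical geodesics of the cycle, and those with $c_2=0$ contribute zero. Modulo translation, the others are given by
$$(a,c)=\pm\big((\alpha,0),(\beta,\delta)\big),$$
with $\alpha,\beta,\delta$ as above. Each crosses the horocycle once, downwards, with weight $\delta^k$. The total is $\pm2\sigma_{k+1}(m)$, with a sign independent of $m$. ∎

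## 7. Proof of the theorem

Let $r=n-3$. By Propositions 4 and 5, any linear relation among the $\rho_n^*A_m$ also holds among the $\bar A_m$, and likewise for $B$. It therefore suffices to prove the following.

**Proposition 7.** Let $r\geq3$. If $r$ is even, the $\bar A_m$ span a space of dimension at least $s_{r+2}$. If $r$ is odd, the $\bar B_m$ span a space of dimension at least $s_{r+3}+1$.

*Proof.* Write $W=\mathbb Ze\oplus\overline W$ and $w=w_0e+\bar w$. Orient $W$ so that $\det(e,w,w')=\det(\bar w,\bar w')$.

Restrict to $\mathrm{SL}(W)$, and identify $x\wedge y\in\Lambda^2W^*$ with the vector $c\in W$ defined by
$$x\wedge y=\det(\cdot,\cdot,c).$$
Then $V_r=\mathrm{Sym}^rW_{\mathbb Q}$. For a frame of determinant $m$, the vector $c$ spans $U_\tau$, we have $\det(a,b,c)=m$, and the coefficient in the cycle is $c^r$.

Let $N=\overline W^*$. The stabilizer of $e$ in $\mathrm{SL}(W)$ is $P_1=N\rtimes \mathrm{SL}_2(\mathbb Z)$. Write $\operatorname{res}$ for restriction to $P_1$, followed by the coefficient map $c^r\mapsto\bar c^{\,r}$.

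The group $\mathrm{SL}_2(\mathbb Z)$ has rational cohomological dimension one. Hence the first step of the Hochschild–Serre filtration of $H^{1+k}(P_1;\mathrm{Sym}^r\overline W_{\mathbb Q})$ is exactly
$$H^1\big(\mathrm{SL}_2(\mathbb Z);H^k(N)\otimes\mathrm{Sym}^r\overline W_{\mathbb Q}\big).\tag{3}$$
We use Lemma 3 to show that the restricted classes lie in (3), and to compute them.

Fix $m$. Choose a smooth positive invariant function $\epsilon$ on $X(\overline W)$ with $m^2\epsilon(\bar q)<\min_{\overline W\setminus0}\bar q$. For $u\in N_{\mathbb R}$, put $\lambda_w(u)=w_0-u(\bar w)$. Define a $P_1$-equivariant map $j_1\colon X(\overline W)\times N_{\mathbb R}\to X(W)$ by sending $(\bar q,u)$ to the form
$$q(w,w')=\epsilon(\bar q)\,\lambda_w(u)\lambda_{w'}(u)+\bar q(\bar w,\bar w').\tag{4}$$

For such a form $q$, any integral endomorphism of norm at most $m$ maps $e$ into $\mathbb Ze$. Applying this to the endomorphisms of §3 gives two facts.

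* If $j_1$ meets a term $D_\tau$ of $\mathcal B_m$, then $e\in\langle a,b\rangle$ or $e\in\mathbb Rc$.
* If $j_1$ meets a term $D'_\tau$ of $\mathcal A_m$, then $e$ is proportional to one of $a,b,c$.

Terms with $e\in\mathbb Rc$ have coefficient $\bar c^{\,r}=0$, and we discard them.

**The classes $\bar A_m$, for $r$ even.** Here $D'_\tau$ is co-oriented by
$$dq(a,c)\wedge dq(b,c)\wedge dq(a,b).\tag{5}$$
Changing the sign of $(a,x)$, or of $(b,y)$, preserves both (5) and $c^r$. So we may count only the frames with $b=-e$ or with $a$ a positive multiple of $e$, and then double the result.

*Frames with $b=-e$.* Each $N$-orbit contains exactly one frame with $y(w)=-w_0$. For this frame, $a$ and $c$ lie in $\overline W$, and $x(w)=\det(\bar w,\bar c)$. So the $N$-orbits correspond bijectively to pairs $(\bar a,\bar c)$ of determinant $m$.

By (4), the preimage of $D'_\tau$ is cut out transversally and equals
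$$\gamma_{\bar a,\bar c}\times\{\lambda_a=\lambda_c=0\}.$$
The second factor is a point. On this preimage, (5) is a positive multiple of
$$d\bar q(\bar a,\bar c)\wedge d\lambda_c\wedge d\lambda_a.$$
Since $\det(\bar a,\bar c)>0$, the forms $d\lambda_c\wedge d\lambda_a$ all give the same orientation of $N_{\mathbb R}$. Use it to identify $H^2(N)$ with $\mathbb Q$. By Lemma 3, these frames contribute $\omega_m^r$.

*Frames with $a=(m/\nu)e$, where $\nu$ is a positive divisor of $m$.* Here $x(e)=\nu$ and $y(e)=0$. Write $y(w)=\det(\bar w,c')$ with $c'\in\overline W$. Then $\det(\bar b,c')=1$ and $\bar c=\nu c'$.

Fix $\nu$ and $(\bar b,c')$. Using $N$, we can arrange that $b_0=0$. Then $x|_{\overline W}$ is an arbitrary element of the annihilator of $\bar b$, which is infinite cyclic. The stabilizer of $b$ in $N$ translates $x|_{\overline W}$ by the multiples of $\nu$ in this group. So there are exactly $\nu$ orbits.

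For each frame, the preimage is transversally $\gamma_{\bar b,c'}\times\{\lambda_b=\lambda_c=0\}$. On it, (5) is a positive multiple of
$$d\lambda_c\wedge d\bar q(\bar b,\bar c)\wedge d\lambda_b=-\,d\bar q(\bar b,\bar c)\wedge d\lambda_c\wedge d\lambda_b .$$
The coefficient is $\nu^r(c')^r$. These frames therefore contribute $-\nu^{r+1}\omega_1^r$.

Adding the contributions gives
$$\operatorname{res}\bar A_m=2\big(\omega_m^r-\sigma_{r+1}(m)\,\omega_1^r\big).$$
By Lemma 6, for each normalized cuspidal eigenform $f$ of weight $r+2$,
$$\phi_f(\operatorname{res}\bar A_m)=2\big(a_m(f)-\sigma_{r+1}(m)\big).\tag{6}$$
These $s_{r+2}$ sequences in $m$ are linearly independent. This proves the first assertion.

**The classes $\bar B_m$, for $r$ odd.** The co-oriented submanifold $D_\tau$ depends only on the ray of $\alpha=a\wedge b$ and the line of $c$. Denote it by $D_{\alpha,c}$, and put
$$\beta_m=\Big[\sum_{\substack{\alpha\in\Lambda^2W,\ c\in W\\ \det(\alpha\wedge c)=m}}D_{\alpha,c}\otimes c^r\Big]\in H^2(\mathrm{SL}(W);V_r).$$

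A lattice of rank two has $\sigma_1(h)$ sublattices of index $h$. So a given $\alpha$ comes from $\sum_{i\mid\alpha}i$ classes of pairs $(a,b)$. Likewise, a given $c$ comes from $\sum_{l\mid c}l$ classes of pairs $(x,y)$. Hence, on $\mathrm{SL}(W)$,
$$\bar B_m=\sum_{il\mid m}i\,l^{\,r+1}\,\beta_{m/(il)}.$$
This relation is unitriangular, so it suffices to bound the span of the $\beta_m$.

The terms of $\beta_m$ that contribute to $\operatorname{res}\beta_m$ have $\alpha=e\wedge a$ for a unique $a\in\overline W$, and $\det(a,\bar c)=m$. By (4), the preimage of $D_{\alpha,c}$ is transversally
$$\gamma_{a,\bar c}\times\{u:u(\bar c)=c_0\},$$
co-oriented by
$$d\lambda_c\wedge d\bar q(a,\bar c)=d\bar q(a,\bar c)\wedge du(\bar c).$$

Summing over $c_0\in\mathbb Z$ turns the second factor into $\{u:u(\bar c)\in\mathbb Z\}$. Its class is $\bar c\in\overline W_{\mathbb Q}=H^1(N)$. Lemma 3 now gives
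$$\operatorname{res}\beta_m=\Big[\sum_{\det(a,\bar c)=m}\gamma_{a,\bar c}\otimes\bar c\otimes\bar c^{\,r}\Big].$$
The multiplication map $\overline W\otimes\mathrm{Sym}^r\overline W\to\mathrm{Sym}^{r+1}\overline W$ sends this class to $\omega_m^{r+1}$. By Lemma 6, the $\omega_m^{r+1}$ span a space of dimension at least $s_{r+3}+1$. ∎

Since $r+2=n-1$ and $r+3=n$, the theorem follows.

**Example.** Take $n=13$ and $m=2$, the analogue of the bielliptic case. For the cusp form $\Delta$ of weight 12, the right side of (6) is $2(-24-2049)\ne0$. Thus $\rho_{13}^*A_2$ is an explicit nonzero class in $H^{23}(\mathrm{Out}(F_{13}))$. It is detected by the same cusp form that shows the bielliptic cycle on $\mathcal M_{12}$ to be nontautological.

## References

[AB] A. Ash, A. Borel, *Generalized modular symbols*, in Lecture Notes in Math. 1447, Springer, 1990.

[AMP] A. Ash, J. Miller, P. Patzt, *Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n(\mathbb Z)$ and $GL_n(\mathbb Z)$*, arXiv:2404.13776.

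[Ba] L. Bartholdi, *The rational homology of the outer automorphism group of $F_7$*, New York J. Math. 22 (2016).

[BCG] N. Bergeron, P. Charollois, L. García, *Transgressions of the Euler class and Eisenstein cohomology of $GL_N(\mathbb Z)$*, Jpn. J. Math. 15 (2020).

[BCGP] F. Brown, M. Chan, S. Galatius, S. Payne, *Hopf algebras in the cohomology of $\mathcal A_g$, $GL_n(\mathbb Z)$, and $SL_n(\mathbb Z)$*, arXiv:2405.11528.

[Br] B. Brück, *(Non-)Vanishing of high-dimensional group cohomology*, arXiv:2404.15026.

[BT] G. Baumslag, T. Taylor, *The centre of groups with one defining relator*, Math. Ann. 175 (1968).

[BV] M. Borinsky, K. Vogtmann, *The Euler characteristic of the moduli space of graphs*, Adv. Math. 432 (2023).

[CFP] T. Church, B. Farb, A. Putman, *A stability conjecture for the unstable cohomology of $SL_n\mathbb Z$, mapping class groups, and $Aut(F_n)$*, arXiv:1208.3216.

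[CHKV] J. Conant, A. Hatcher, M. Kassabov, K. Vogtmann, *Assembling homology classes in automorphism groups of free groups*, arXiv:1501.02351.

[Co] J. Conant, *The Lie Lie algebra*, arXiv:1505.01192.

[CV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).

[GP] T. Graber, R. Pandharipande, *Constructions of nontautological classes on moduli spaces of curves*, Michigan Math. J. 51 (2003).

[KMP] A. Kupers, J. Miller, P. Patzt, *The Morita classes are nonzero*, preprint, 2026 (cited from memory).

[Ko] M. Kontsevich, *Formal (non)commutative symplectic geometry*, The Gelfand Mathematical Seminars 1990–1992, Birkhäuser, 1993.

[Mo] S. Morita, *Structure of the mapping class groups of surfaces: a survey and a prospect*, Geom. Topol. Monogr. 2 (1999).

[MSS] S. Morita, T. Sakasai, M. Suzuki, *An abelian quotient of the symplectic derivation Lie algebra of the free Lie algebra*, arXiv:1608.07645.

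[O8] *The homology of $\mathrm{Out}(F_8)$ and $\mathrm{Aut}(F_7)$*, arXiv:2609.30872.

[vZ] J. van Zelm, *Nontautological bielliptic cycles*, Pacific J. Math. 294 (2018).
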